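\documentclass{article}

\usepackage{amsthm,amsmath,amssymb,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ol}{\overline}
\newcommand{\dia}[1]{{\langle#1\rangle}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Slopes of Overconvergent Automorphic Forms of Arbitrary Rank near the Boundary of Weight Space}
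\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group over an unramified extension of $\Q_p$, with $p$ odd. We study overconvergent forms on definite groups with local component $G$, at boundary weights which are equally ramified along all roots. When all mod $p$ forms of pro-$p$ Iwahori level are ordinary, as happens for tr\`es ramifi\'ee residual representations, we give a closed formula for all overconvergent and all classical slopes. This proves the higher rank analogue of the halo conjecture, arithmetic progressions included, for these forms and weights. For $\GL_n(\Q_p)$ with $p\geq n$, we show that the same formula holds up to a uniformly bounded error for every absolutely irreducible residual representation.
\end{abstract}

\section{Introduction}\label{Section:Intro}

Let $p$ be an odd prime and $F$ the unramified extension of $\Q_p$ of degree $f$. Put $q=p^f$, let $\Sigma$ be the set of embeddings of $F$ in $\C_p$, and normalize $v(p)=1$. Let $G$ be a split connected reductive group over $\cO_F$, not a torus, with Borel subgroup $B=TN$ and positive roots $\Phi^+$. Let $I_1\subseteq G(\cO_F)$ be the preimage of $N(\F_q)$, and write $T(\cO_F)=\Delta\times T_1$ with $\Delta=T(\F_q)$. Fix the ring of integers $\cO\subseteq\C_p$ of a large finite extension of $\Q_p$, with residue field $\F$.

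By a {\em space of $p$-adic automorphic forms} we mean an $\cO[G(F)]$-module $\Pi$ whose restriction to $I_1$ is a finite sum of copies of the continuous functions $C(I_1,\cO)$. The standard example is the completed $H^0$, at sufficiently small tame level, of a group which is compact at infinity and equals $G(F)$ at some place above $p$. Any Hecke localization of it is another example. We say that $\Pi$ is {\em of unitary type} if it is such a localization for a definite unitary group of rank $n$, split above $p$, and the associated global mod $p$ Galois representation $\bar r$ is absolutely irreducible. In that case $G=\GL_n$.

A {\em weight} is a continuous character $\kappa:T(\cO_F)\to\C_p^\times$. The space $S_\kappa$ of overconvergent forms consists of the $\Q_p$-locally analytic vectors of $\Pi\hat\otimes\C_p$ on which $B(\cO_F)$ acts through $\kappa$. Each dominant cocharacter $\lambda$ gives an operator
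$$U_\lambda=\sum_{u\in N(\cO_F)/tN(\cO_F)t^{-1}}ut,\qquad t=\lambda(p).$$
The {\em slope} of a simultaneous eigenform with nonzero eigenvalues is the element $s\in X^*(T)\otimes\Q$ for which $\dia{s,\lambda}$ is the valuation of the $U_\lambda$-eigenvalue. Slopes are counted with the dimensions of the generalized eigenspaces.

Let $0<\tau\leq 1/(p-1)$. We call $\kappa$ {\em regular of radius $\tau$} if $v(\kappa(g)-1)\geq\tau$ for all $g\in T_1$, and if each of the numbers
$$T_{\alpha,\sigma}=\sum_{b\in\F_q^\times}\sigma([b])^{-1}\,\kappa\big(\alpha^\vee(1+p[b])\big),\qquad (\alpha,\sigma)\in\Phi^+\times\Sigma,$$
has valuation exactly $\tau$. For $\GL_n(\Q_p)$, in the usual coordinates $T_i=\kappa_i(1+p)-1$, this says that $v(T_i)\geq\tau$ and $v(T_i-T_j)=\tau$ for $i\neq j$.

For a family $a=(a_{\alpha,\sigma})$ of nonnegative integers indexed by $\Phi^+\times\Sigma$, put
$$s(a)=\sum_{\alpha,\sigma}\Big(a_{\alpha,\sigma}-\Big\lfloor\frac{a_{\alpha,\sigma}}{p}\Big\rfloor\Big)\alpha,\qquad \omega_a=\prod_{\alpha,\sigma}(\sigma\circ\alpha)^{a_{\alpha,\sigma}}.$$
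Let $H=(\Pi\otimes\F)^{I_1}$ be the finite dimensional space of mod $p$ forms, and let $m(\psi)$ be the multiplicity of $\psi|_\Delta$ in $H$. Let $\cH_\kappa$ be the multiset to which each $a$ contributes $m(\kappa\omega_a^{-1})$ copies of $s(a)$. Call $\Pi$ {\em totally ordinary} if the $U_\lambda$ are invertible on $H$. Our main result is the following.

\begin{theorem}\label{Theorem:Main}
Let $\kappa$ be regular of radius $\tau$.
\begin{enumerate}[(i)]
\item For every $\Pi$ and every strictly dominant $\lambda$, the Newton polygon of $U_\lambda$ on $S_\kappa$ lies on or above the polygon with slopes $\tau\dia{s,\lambda}$, $s\in\cH_\kappa$.
\item If $\Pi$ is totally ordinary, the multiset of slopes of $S_\kappa$ is exactly $\tau\cH_\kappa$.
\item If $\Pi$ is of unitary type and $\bar r|_{G_F}$ is tr\`es ramifi\'ee (see Section \ref{Section:TresRam}), then $\Pi$ is totally ordinary.
\end{enumerate}
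\end{theorem}

Adding $p(q-1)$ to $a_{\alpha,\sigma}$ preserves $\omega_a|_\Delta$ and adds $(p-1)(q-1)\alpha$ to $s(a)$. So in case (ii) the slopes form finitely many multidimensional arithmetic progressions. Also, the vertices of the Newton polygons do not move horizontally with $\kappa$. As in \cite{LWX}, it follows that over the regular weights the eigenvariety is a disjoint union of pieces finite over weight space, with slope $\tau s$ on the piece indexed by $s$.

For classical forms, let $c\geq2$ and let $\chi$ be a character of $T(\cO_F)$ such that $\chi$ and all $\chi\circ\alpha^\vee$ have conductor $p^c$. We call such a $\chi$ {\em regular of conductor $p^c$}. Let $V_\mu$ be the irreducible algebraic representation of $\prod_\sigma G$ with highest weight $\mu=(\mu_\sigma)$, and let $S^{\cl}_{\mu\chi}\subseteq S_{\mu\chi}$ be the subspace of locally algebraic vectors. For $\nu=(\nu_\sigma)$ write $\ol\nu=\sum_\sigma\nu_\sigma$.

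\begin{theorem}\label{Theorem:Classical}
If $\Pi$ is totally ordinary, the slopes of $S^{\cl}_{\mu\chi}$ are
$$\ol{\mu}-\ol{\nu}+\frac{s(a)}{p^{c-2}(p-1)},\qquad\text{with multiplicity } m(\chi\nu\omega_a^{-1}).$$
Here $\nu$ runs over the weights of $V_\mu$, with multiplicity, and $0\leq a_{\alpha,\sigma}<p^{c-1}$.
\end{theorem}

Without total ordinarity the formula must fail in slope $0$ (Remark \ref{Remark:Converse}). Our third theorem shows that it never fails by much.

\begin{theorem}\label{Theorem:All}
Let $\Pi$ be of unitary type, with $F=\Q_p$ and $p\geq n$, and let $\lambda$ be strictly dominant. There is a constant $C$ such that, for every regular $\kappa$ and every $j$, the $j$-th smallest slope of $U_\lambda$ on $S_\kappa$ differs from the $j$-th smallest element of $\tau\dia{\cH_\kappa,\lambda}$ by at most $C\tau$. Equivalently, with $d=n(n-1)/2$, this slope is
$$\tau\Big((j/A_\kappa)^{1/d}+O(1)\Big),\qquad A_\kappa=\frac{m_\kappa\, p^d}{(p-1)^{d+n-1}\,d!\,\prod_{\alpha>0}\dia{\alpha,\lambda}},$$
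where $m_\kappa$ is the dimension of the part of $H$ on which the scalars in $\Delta$ act through $\kappa$. (If $m_\kappa=0$ there are no forms.)
\end{theorem}

Formulas of this kind were first found for small primes, by Buzzard and Kilford \cite{BK} among others. Kilford and McMurdy \cite{KM} obtained the slopes $\frac16\lfloor 9i/7\rfloor$ in level $49$, and raised the prospect of a general argument. The resulting halo conjecture was proved by Liu, Wan and Xiao \cite{LWX} for definite quaternion algebras over $\Q$. It was extended to modular curves in \cite{DY}, and to Hilbert modular forms with $p$ totally split in \cite{RZ}. Exact slopes follow from the ghost theorems of \cite{LTXZ} and, in the tr\`es ramifi\'ee case, of Wang \cite{Wang}. All of these results concern $\GL_2(\Q_p)$ or products of copies of it. For $\GL_2(F)$, Birkbeck \cite{Birkbeck} conjectured from computations a pattern which has the shape of Theorem \ref{Theorem:Classical}. For $\GL_n(\Q_p)$, Ye \cite{Ye} found the order of growth of the Newton polygon, by a lower bound based on \cite{JN} and an upper bound at certain weights. She points out that her bounds do not meet, and that the method of \cite{LWX} breaks down because classical slopes need not be the smallest ones. To our knowledge, no exact formula or sharp asymptotic has appeared for $n>2$, or for $F\neq\Q_p$.

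We therefore prove Theorem \ref{Theorem:Main}(ii) without using classical forms. In Section \ref{Section:Forms} we factor $U_\lambda$ along a segment in the apartment of $T$, with one trace map for each wall. In Section \ref{Section:Norms} we attach a norm to each point of the segment. These norms use Lazard's technique \cite{Lazard}, as do those of \cite{JN}, and the term $\lfloor a/p\rfloor$ comes from the rank one estimate of \cite{LWX}. All of the contraction in $U_\lambda$ then happens between the walls. Equality in the lower bound becomes a condition on each wall separately, and Section \ref{Section:Wall} verifies it by a calculation in the Steinberg representation of $\SL_2(\F_q)$. Theorem \ref{Theorem:All} is proved in Section \ref{Section:All} by another method: we use $(\varphi,\Gamma)$-modules to build subharmonic functions on the eigenvariety which count slopes.

We say nothing about weights which are not regular. Nor do we claim that the slopes in Theorem \ref{Theorem:All} form exact arithmetic progressions.

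\section{Overconvergent Automorphic Forms}\label{Section:Forms}

Fix a regular weight $\kappa$ of radius $\tau$ and a strictly dominant $\lambda$. Extend scalars to a complete algebraically closed field $\Omega$ with value group $\R$ and residue field $\ol\Omega$. Choose a homomorphism $e\mapsto\varpi^e$ from $\R$ to $\Omega^\times$ with $v(\varpi^e)=\tau e$.

\subsection{Coordinates}

For $x$ in the apartment of $T$ and $r>0$, let $G_{x,r}$ be the Moy--Prasad subgroup of depth $r$ \cite{MP}. It is the product, in any order, of its intersections with $T$ and with the root subgroups, and $[G_{x,r},G_{x,r'}]\subseteq G_{x,r+r'}$. If $x$ lies in an open alcove $C$, then $I_C=G_{x,0+}$ is a conjugate of $I_1=I_{C_0}$. Each root subgroup meets $I_C$ in a copy of $\cO_F$, of some depth $r\in(0,1)$, and $p^j\cO_F$ has depth $r+j$. We write $r_\alpha(x)$ for this depth in the case of the negative root $-\alpha$. It is an affine function on $C$. The group $T_1^{p^j}$ has depth $1+j$.

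If $u:\cO_F\to I_C$ parametrizes one of these root groups, put
$$X_\sigma=\sum_{b\in\F_q^\times}\sigma([b])^{-1}u([b]),\qquad X'_\sigma=\sum_{b\in\F_q^\times}\sigma([b])^{-1}u(p[b]).$$
The completed group ring of $u(\cO_F)$ is the power series ring over $\cO$ in the $X_\sigma$, and
\begin{equation}\label{Eq:Frobenius}
X_\sigma^p\equiv X'_{\sigma\circ\Fr}\quad\text{modulo $p$ times the augmentation ideal.}
\end{equation}
After ordering the negative roots we obtain monomials $X^a$ in their variables. Conjugation by $\Delta$ acts on $X^a$ through $\omega_a^{-1}$.

The dual $M=\Hom_\cO(\Pi,\cO)$ is a free right $\cO[[I_C]]$-module. It has a basis $(\mm_l)$ of $\Delta$-eigenvectors, whose characters are those occurring in $H_C=(\Pi\otimes\F)^{I_C}$. Let $S_C$ be the space of locally analytic vectors on which $B\cap I_C$ acts through $\kappa$. By Amice's theorem, the coordinates $\phi\mapsto\dia{\mm_l,X^a\phi}$ identify $S_C$ with the space of exponentially decaying families. The space $S_\kappa$ is the $\kappa$-eigenspace of $\Delta$ in $S_{C_0}$. Its coordinates are those for which $\mm_l$ has character $\kappa\omega_a^{-1}$, so they are indexed by $\cH_\kappa$.

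These coordinates are orthogonal for the Banach norms of \cite{JN}. Hence the coefficients of the characteristic series of $U_\lambda$ are, up to sign, the sums of the principal minors of its matrix. Rescaling the coordinates does not change these minors (compare \cite[\S2]{LWX}).

\subsection{Factoring $U_\lambda$}\label{Section:Factor}

Choose a generic point $x(1)\in C_0$, put $x(0)=t\cdot x(1)$, and join them by a segment $x(\theta)$. It crosses walls one at a time. Between the walls, $r_\alpha(x(\theta))$ decreases at the rate $\dia{\alpha,\lambda}$.

Suppose that the segment passes from $C^-$ to $C^+$ at a point $x_0$, on a wall for the positive root $\alpha$. Put $P=G_{x_0,0+}$. The wall determines a homomorphism $\SL_2(\cO_F)\to G(F)$. Write $u$ and $\bar u$ for its upper and lower unipotent subgroups, and abbreviate $u([c])$ to $u_c$ for $c\in\F_q$. Then
$$I_{C^+}=P\,u(\cO_F),\qquad I_{C^-}=P\,\bar u(\cO_F).$$
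The trace $\sum_c u_c$ maps $S_{C^-}$ to $S_{C^+}$, and $H_{C^-}$ to $H_{C^+}$. On both $S_{C_0}$ and $H$, the operator $U_\lambda$ is $t$ followed by the traces at the successive walls.

Put $W=M\otimes_{\cO[[P]]}\ol\Omega$, and make it a left $\SL_2(\F_q)$-module by inversion. It is free over both unipotent subgroups $U$ and $\ol U$. The coinvariants $W_U$ and $W_{\ol U}$ are dual to $H_{C^+}$ and $H_{C^-}$. The group rings of $U$ and $\ol U$ have the same nowhere vanishing Brauer character on $\Delta$. It follows that $H_{C^+}\cong H_{C^-}$ as $\Delta$-modules. Thus the $\kappa$-eigenspace of $S_C$ has coordinates indexed by $\cH_\kappa$ for every alcove on the segment.

\subsection{Classical Forms}

Let $\chi$ be regular of conductor $p^c$, and put $\tau=1/(p^{c-2}(p-1))$. The leading term of $\chi(\alpha^\vee(1+p[b]))-1$ is a nonzero multiple of $\mathrm{Tr}_{\F_q/\F_p}(b_0b)$ for some $b_0\neq0$. Since $\sum_b\sigma(b)^{-1}\mathrm{Tr}(b_0b)=-\sigma(b_0)$, the weight $\chi$ is regular of radius $\tau$. So is $\mu\chi$ for any algebraic $\mu$, because $\mu\equiv1\pmod p$ on $T_1$.

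Since $M$ is free, the locally analytic BGG resolution (\cite{Jones}, \cite[\S3]{Urban}) gives a resolution of $S^{\cl}_{\mu\chi}$. On slopes it yields the identity of signed multisets
\begin{equation}\label{Eq:BGG}
\mathrm{slopes}(S^{\cl}_{\mu\chi})=\sum_w\mathrm{sgn}(w)\Big(\ol{\mu}-\ol{w\cdot\mu}+\mathrm{slopes}(S_{(w\cdot\mu)\chi})\Big).
\end{equation}
Here $w$ runs over the Weyl group of $\prod_\sigma G$, and $w\cdot\mu=w(\mu+\rho)-\rho$, where $\rho$ is half the sum of the positive roots.

\section{Explicit Norms}\label{Section:Norms}

Put $\beta(r)=\max\{r,\,1+(p-1)(r-1)\}$. This function is convex with $\beta(0)=0$, and hence superadditive. Let $x$ lie in the open alcove $C$. Define $\Fil^e\subseteq\cO[[I_C]]$ to be the closed span of the products
$$c\,(g_1-1)\cdots(g_j-1),\qquad g_i\in G_{x,r_i},\quad (p-1)v(c)+\textstyle\sum_i\beta(r_i)\geq e.$$
Choose variables as above for all root groups, and variables $g-1$ for a basis of $T_1$. If a variable belongs to a factor of depth $r$ (so $r=1$ for $T_1$), give its $i$-th power the degree
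$$d_r(i)=ri+(1-r)\lfloor i/p\rfloor.$$
The degree of a monomial is the sum over its variables. A scalar $c$ has degree $(p-1)v(c)$.

\begin{lemma}\label{Lemma:PBW}
For any ordering of the factors of $I_C$, the ideal $\Fil^e$ consists of the series in ordered monomials all of whose terms have degree at least $e$.
\end{lemma}

\begin{proof}
Call the latter set $A^e$. We have $d_r(i+pj)=ir+j\beta(r+1)$ for $0\leq i<p$, and $p-1+r\geq\beta(r+1)$. So Equation \ref{Eq:Frobenius} gives $A^e\subseteq\Fil^e$.

Within a single factor, $A^\bullet$ is multiplicative because $d_r$ is superadditive. If $g$ lies in this factor, then $g^{p^j}-1\in A^{\beta(r+j)}$. This is clear for $j=0$. For $j=1$ it holds because $g^p-1$ is congruent modulo $p$ to a series in the $p$-th powers of the variables. For larger $j$, note that if $y\in A^e$ with $e\geq1$, then $(1+y)^p-1\in A^{e+p-1}$.

Now work in $\Fil^e/\Fil^{>e}$. Factoring each $g_i$, we may assume that it lies in a single factor of $I_C$. The identity
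$$(g-1)(h-1)-(h-1)(g-1)=(ghg^{-1}h^{-1}-1)hg$$
and the superadditivity of $\beta$ let us reorder a product, at the cost of shorter products in $\Fil^e$. By induction on the length, $\Fil^e=A^e+\Fil^{>e}$. The jumps of the filtration are discrete, and $\Fil^e$ tends to $0$ in the profinite topology. Hence $\Fil^e=A^e$.
\end{proof}

Write $d_x(a)$ for the degree of $X^a$. It extends to an affine function of $x$ on the closure $\ol C$. Call $h(a)=\dia{s(a),\lambda}$ the {\em height} of $a$. Along our segment we have
\begin{equation}\label{Eq:Speed}
\frac{d}{d\theta}\,d_{x(\theta)}(a)=-h(a).
\end{equation}

Let $D_C=\cO[[I_C]]\hat\otimes_{\cO[[B\cap I_C]]}\kappa$, a module of power series $\sum c_aX^a$, and let $\cD_C=M\otimes_{\cO[[I_C]]}D_C$. The space $\cD_C$ pairs with $S_C$. For $x\in\ol C$ put
$$v_x\Big(\sum c_aX^a\Big)=\min_a\big(v(c_a)+\tau d_x(a)\big).$$
Extend this to $\cD_C$ using the basis $(\mm_l)$. We complete for $v_x$ without further mention.

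A {\em standard basis} of $\cD_C$ is a basis $\mm_l\otimes X^a$, for any choice of eigenbasis, of parametrizations and of ordering of the roots. For any one root we also allow $X_\sigma^{i+pj}$ to be replaced by $X_\sigma^i(X'_{\sigma\circ\Fr})^j$, where $0\leq i<p$. We {\em normalize at $x$} by dividing each basis vector by $\varpi^{d_x(a)}$.

\begin{proposition}\label{Prop:Norms}
Let $x\in\ol C$.
\begin{enumerate}[(i)]
\item The group $I_C$ preserves $v_x$ on $D_C$. If $g\in G_{x,r}$ with $r>0$, then $g-1$ raises $v_x$ by at least $\tau\beta(r)$.
\item Every standard basis, normalized at $x$, is orthonormal.
\item If $x=x(\theta)$ lies in $C$, the transition matrix between two normalized standard bases has a reduction which is block diagonal with respect to height.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x\in C$, and apply Lemma \ref{Lemma:PBW} with the negative roots first. Since $(p-1)\tau\leq1$ and $v(\kappa-1)\geq\tau$ on $T_1$, the image of $\Fil^e$ in $D_C$ has $v_x\geq\tau e$. As $\Fil^eX^a\subseteq\Fil^{e+d_x(a)}$, every element of $\Fil^e$ raises $v_x$ by at least $\tau e$. This gives (i). It also shows that a change of eigenbasis, parametrization or ordering has norm at most $1$ in both directions. The substitution of $X'$ for $X^p$ has norm less than $1$ after subtracting the identity, by Equation \ref{Eq:Frobenius}, since $p-1+r>\beta(r+1)$ for $r<1$. This gives (ii). Both statements are inequalities on matrix entries, so they pass to $\ol C$ by continuity.

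For (iii), an entry $c$ linking the index $a$ to the index $a'$ satisfies
$$v(c)+\tau d_x(a')-\tau d_x(a)\geq0\qquad\text{for all }x\in C.$$
If equality holds at $x(\theta)\in C$, the derivative in $\theta$ vanishes. Then $h(a)=h(a')$ by Equation \ref{Eq:Speed}.
\end{proof}

\section{Explicit Formulas at a Wall}\label{Section:Wall}

Keep the notation of Section \ref{Section:Factor}, normalize at $x_0$, and order the root $-\alpha$ first. Let $X_\sigma$ be its variables for $C^-$, which have depth $0$ at $x_0$. Its variables for $C^+$ are $Y_\sigma=X'_\sigma$, of depth $1$. Let $\eta$ run over the normalized monomials in the other negative roots. We have
$$\cD_{C^-}=M\otimes_{\cO[[P]]}D_{C^+},$$
with standard basis $\mm_lX^i\otimes Y^j\eta$, where $0\leq i_\sigma<p$. The transpose of the trace is the map $\cD_{C^+}\to\cD_{C^-}$ given by
\begin{equation}\label{Eq:Trace}
\mm\otimes\delta\longmapsto\sum_{c\in\F_q}\mm u_c^{-1}\otimes u_c\delta.
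\end{equation}
The $\mm_lX^i$ form a basis of $M$ over $\cO[[P]]$, so this map has norm at most $1$ by Proposition \ref{Prop:Norms}.

Let $\ol D$ be the reduction of the unit ball of $D_{C^+}$. The group $P$ acts trivially on it, so the reduction of $\cD_{C^-}$ is $W\otimes\ol D$. Let $y_\sigma$ be the operator on $\ol D$ induced by $Y_\sigma/T_{\alpha,\sigma}$. Since $\kappa$ is regular, the $y^j\eta$ form a basis of $\ol D$. Let $\ol D_{\leq\xi}$ be the span of those of height at most $\xi$. Put $\ell=\dia{\alpha,\lambda}$. By the definition of height, $y_\sigma$ raises this filtration by at most $\ell$, and $y_\sigma^p$ raises it by $(p-1)\ell$.

\begin{lemma}\label{Lemma:Translation}
On $\ol D$ we have
$$u_c\,y_\sigma=(y_\sigma+\sigma(c))\,u_c\qquad\text{and}\qquad (u_c-1)\ol D_{\leq\xi}\subseteq\ol D_{\leq\xi-\ell}.$$
\end{lemma}

\begin{proof}
The operator $(g-1)/\varpi$ on $\ol D$ is additive in $g\in G_{x_0,1}$, and vanishes for $g\in G_{x_0,1+}$. Since $p>2$ we have $\beta(1+r)>1+\beta(r)$ for $r>0$. So this operator commutes with $(g'-1)/\varpi^{\beta(r)}$ for every $g'\in G_{x_0,r}$. The latter operators generate $\ol D$ from the vector $1$, by Equation \ref{Eq:Frobenius}. Hence for $g\in B\cap G_{x_0,1}$ the operator $(g-1)/\varpi$ is the scalar $(\kappa(g)-1)/\varpi$. Now in $\SL_2$ we have
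$$u_c\,\bar u(p[b])\,u_c^{-1}\equiv\bar u(p[b])\,\alpha^\vee(1+p[bc])\,u(-p[bc^2])\pmod{p^2}.$$
Multiplying by $\sigma([b])^{-1}$ and summing over $b$ gives the first formula.

Move a distance $\epsilon>0$ in $\theta$ into $C^+$. There $u_c$ has depth $\epsilon\ell$. So an entry $\gamma$ of $u_c-1$ linking $a$ to $a'$ satisfies
$$v(\gamma)+\tau\big(d_{x_0}(a')-\epsilon h(a')\big)\geq\tau\big(d_{x_0}(a)-\epsilon h(a)+\epsilon\ell\big).$$
If the entry survives in $\ol D$, equality holds at $\epsilon=0$. Hence $h(a')\leq h(a)-\ell$.
\end{proof}

\begin{lemma}\label{Lemma:Steinberg}
The trace $H_{C^-}\to H_{C^+}$ is bijective if and only if $W$ is a sum of copies of the Steinberg representation of $\SL_2(\F_q)$.
\end{lemma}

\begin{proof}
The dual of the trace is $\sum_cu_c:W_U\to W_{\ol U}$. This is bijective for the Steinberg representation. Any other simple module $V$ has dimension less than $q$, so it is killed by $\sum_cu_c$, while $V_{\ol U}\neq0$. If the map is surjective, such a $V$ cannot be a quotient of $W$. Then every simple quotient of $W$ is the Steinberg representation, which is projective, and the claim follows.
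\end{proof}

\begin{proposition}\label{Prop:Wall}
Suppose that $H_{C^-}\to H_{C^+}$ is bijective. Then there are standard bases such that, for every $\xi$, the submatrix of the map in Equation \ref{Eq:Trace} formed by the rows and columns of height at most $\xi$ has invertible reduction.
\end{proposition}

\begin{proof}
The Steinberg representation is $\bigotimes_\sigma\mathrm{Sym}^{p-1}$. On it we have
$$u_c=\prod_\sigma\exp(\sigma(c)e_\sigma),\qquad \bar u([c])=\prod_\sigma\exp(\sigma(c)f_\sigma),\qquad e_\sigma^p=f_\sigma^p=0.$$
Choose a $\Delta$-eigenbasis $(w_l)$ of $W^{\ol U}$, and put $w_{l,i}=\prod_\sigma e_\sigma^{p-1-i_\sigma}w_l$ for $0\leq i_\sigma<p$. Lift the $w_l$ to an eigenbasis of $M$ for $C^+$, and the $w_{l,0}$ to an eigenbasis for $C^-$. The element $X_\sigma$ acts as a nonzero multiple of $f_\sigma$. So, up to units, the standard basis of $\cD_{C^-}$ reduces to the vectors
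$$w_{l,i}\otimes y^j\eta,\qquad\text{of height }\ \ell\big(|i|+(p-1)|j|\big)+h(\eta).$$
Write $c^i=\prod_\sigma\sigma(c)^{i_\sigma}$. Orthogonality of the characters of $\F_q^\times$ gives
\begin{equation}\label{Eq:Moments}
\sum_c c^i\,u_cw_l=(\text{unit})\cdot w_{l,i},
\end{equation}
except that a multiple of $w_{l,0}$ must be added when every $i_\sigma=p-1$.

Next we construct $U$-invariants in $\ol D$. Put
$$z_\sigma=y_\sigma-y_{\sigma\circ\Fr^{-1}}^p,\qquad \tilde\eta=\sum_cu_c\Big(\big(1-\textstyle\prod_\sigma y_\sigma^{p-1}\big)\eta\Big).$$
By Lemma \ref{Lemma:Translation}, $z_\sigma$ commutes with $U$. The vector $\tilde\eta$ is fixed by $U$. The polynomial $1-\prod y_\sigma^{p-1}$ vanishes at $(\sigma(c))_\sigma$ for $c\neq0$, so $\tilde\eta\equiv\eta$ modulo the ideal $(y)$. This polynomial raises the filtration by at most $f(p-1)\ell$. On the other hand $\sum_cu_c=\prod_b(u_b-1)^{p-1}$, with $b$ running over an $\F_p$-basis of $\F_q$, and this lowers the filtration by $f(p-1)\ell$. Hence $\tilde\eta\in\ol D_{\leq h(\eta)}$, and so
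$$y^iz^j\tilde\eta\in\ol D_{\leq\ell(|i|+(p-1)|j|)+h(\eta)}.$$

The reduced map sends $w_l\otimes y^iz^j\tilde\eta$ to
$$\sum_cu_cw_l\otimes\prod_\sigma(y_\sigma+\sigma(c))^{i_\sigma}z^j\tilde\eta\equiv\Big(\sum_cc^iu_cw_l\Big)\otimes y^j\eta\pmod{(y)^{|j|+1}}.$$
Let $(l,i,j,\eta)$ run over the indices of height at most $\xi$ for $C^-$. By Equation \ref{Eq:Moments}, the coordinates of these images at the same indices form a triangular matrix with nonzero diagonal. (Order by $|j|$, and then by decreasing $|i|$.) The vectors $w_l\otimes y^iz^j\tilde\eta$ involve only heights at most $\xi$. So our submatrix is surjective. It is square, and hence invertible.
\end{proof}

\section{Proof of the Main Theorem}\label{Section:Main}

\subsection{Overconvergent and Classical Slopes}

\begin{proof}[Proof of Theorem \ref{Theorem:Main}(i) and (ii)]
Cut the segment at each wall, and at one interior point of each resulting piece. At the interior points we change from one standard basis to the next. At $x(0)$ we use the basis transported from $x(1)$ by $t$. By Equation \ref{Eq:Speed}, the transpose of $U_\lambda$ then has the matrix
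$$E_1A_1E_2A_2\cdots A_{k-1}E_k.$$
Here $E_i$ is diagonal with entries $\varpi^{\epsilon_ih(a)}$, where $\epsilon_i>0$ and $\sum\epsilon_i=1$. Each $A_i$ is a transition matrix or a wall matrix, and has integral entries. All of the factors commute with $\Delta$. So we may restrict them to the part belonging to $S_\kappa$, whose indices are given by $\cH_\kappa$ at every stage.

Expand the $j$-th coefficient of the characteristic series by the Cauchy--Binet formula. There is one term for each sequence $J_1,\dots,J_k$ of index sets of size $j$. This term is a product of minors of the $A_i$, multiplied by $\varpi^{\sum\epsilon_ih(J_i)}$, where $h(J)$ is the sum of the heights in $J$. Its valuation is at least $\tau$ times the sum of the $j$ smallest heights. This proves (i).

Now let $\Pi$ be totally ordinary. All $H_C$ have the same dimension, so every trace $H_{C^-}\to H_{C^+}$ on the segment is bijective. Let $j$ be the number of indices of height at most $\xi$. The bound can then be attained only by the term in which every $J_i$ consists of exactly those indices. In that term the minors of the $A_i$ are units, by Propositions \ref{Prop:Norms}(iii) and \ref{Prop:Wall}. So the Newton polygon passes through every vertex of the lower bound, and the two polygons agree.

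Thus the slopes of $S_\kappa$ and the multiset $\tau\cH_\kappa$ have the same image under every strictly dominant $\lambda$. Both pair nonnegatively with dominant cocharacters, since $U_\lambda$ preserves $\Pi$. Given $\xi$, add a small dominant rational cocharacter to $\lambda$, so that it separates the finitely many elements of either multiset with $\dia{s,\lambda}\leq\xi$. This shows that the multiplicities agree where $\dia{s,\lambda}<\xi$, and proves (ii).
\end{proof}

\begin{remark}\label{Remark:Converse}
The blocks of height $0$ at the walls are dual to the traces $H_{C^-}\to H_{C^+}$. So if the formula in (ii) gives the right multiplicity for the slope $0$, for all twists of $\kappa$ by characters of $\Delta$, then $\Pi$ is totally ordinary.
\end{remark}

\begin{proof}[Proof of Theorem \ref{Theorem:Classical}]
Write each index as $a+p^{c-1}b$ with $0\leq a_{\alpha,\sigma}<p^{c-1}$. Then
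$$\tau s(a+p^{c-1}b)=\tau s(a)+\sum b_{\alpha,\sigma}\alpha.$$
On $\Delta$, raising to the power $p^{c-1}$ only permutes the embeddings $\sigma$. So for any algebraic $\mu$, Theorem \ref{Theorem:Main}(ii) says that the slopes of $S_{\mu\chi}$ are given by the stated formula, with $\nu$ running over the weights of the Verma module of highest weight $\mu$. Now apply Equation \ref{Eq:BGG} and the Weyl character formula.
\end{proof}

\subsection{Tr\`es Ramifi\'ee Representations}\label{Section:TresRam}

Let $\omega$ be the mod $p$ cyclotomic character. We call $\bar r|_{G_F}$ {\em tr\`es ramifi\'ee} if it has a stable full flag, with graded pieces $\chi_1,\dots,\chi_n$ starting from the subobject, such that $\chi_i/\chi_{i+1}=\omega$ and each of the $n-1$ successive extension classes in $H^1(F,\omega)$ has nonzero cup product with the unramified class in $H^1(F,\F_p)$. This condition is stable under twists and duality. For $p\geq n$, an example is $\mathrm{Sym}^{n-1}E[p]$, where $E$ is a Tate curve whose parameter has valuation prime to $p$. The argument below is in the spirit of the rank two analysis of \cite{GLS}.

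\begin{lemma}\label{Lemma:Wach}
Suppose that a tr\`es ramifi\'ee representation has a crystalline lift whose consecutive labelled Hodge--Tate weights differ by at most $p$. Then they all differ by exactly $p$.
\end{lemma}

\begin{proof}
Twist so that the lowest jump of the Hodge filtration is $0$ at every embedding. The reduction of the Wach module \cite{Berger} is a $\varphi$-stable lattice over $(\F_q\otimes\F)[[X]]$ in the $(\varphi,\Gamma)$-module, with $\Gamma$ acting trivially modulo $X$. The flag cuts it into rank one pieces $N_i$. Let $b_i\geq0$ be the $X$-adic valuation of $\varphi$ on $N_i$, summed over the $f$ components. Taking determinants, $\sum b_i$ is $p-1$ times the sum of all the jumps.

Identify the $(\varphi,\Gamma)$-module of $\omega$ with $(\F_q\otimes\F)((X))\,dX/(1+X)$. The lattice $\Hom(N_{i+1},N_i)$ in it has components $X^{-j_\sigma}\F[[X]]$. Since $\Gamma$ is trivial modulo $X$, we have $j_\sigma\equiv1\pmod{p-1}$. Let $\gamma$ generate $\Gamma$. The $i$-th extension is given by a pair $(y,z)$ with $(\gamma-1)y=(\varphi-1)z$ and $z_\sigma\in X^{1-j_\sigma}\F[[X]]$. This relation shows that the residue of $z$ is fixed by Frobenius, so all its components are equal. Up to a unit, the residue is the cup product with the unramified class \cite{Herr}, so it is nonzero. Hence $j_\sigma\geq2$, and therefore $j_\sigma\geq p$.

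It follows that $b_{i+1}-b_i=(p-1)\sum_\sigma j_\sigma\geq(p-1)pf$. So the sum of all the jumps is at least $pf\,n(n-1)/2$. This forces every gap to equal $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:Main}(iii)]
Put $K=\GL_n(\cO_F)$, with first congruence subgroup $K_1$. The index of $I_1$ in $K$ is prime to $p$, so $M$ is projective over $\cO[[K]]$. A simple $K$-submodule of $\Pi\otimes\F$ has a $p$-restricted highest weight $\mu$, and it is a constituent of the reduction of $V_\mu$. By projectivity, $\Hom_K(V_\mu,\Pi[1/p])\neq0$. An eigenform in this space gives a crystalline lift of $\bar r|_{G_F}$ whose gaps are the numbers $\mu_{\sigma,i}-\mu_{\sigma,i+1}+1\leq p$. By Lemma \ref{Lemma:Wach}, our submodule is a twist of the Steinberg representation of $\GL_n(\F_q)$.

Such twists are injective, so $(\Pi\otimes\F)^{K_1}$ is a sum of them. Their invariants under a unipotent radical are Steinberg representations of the Levi subgroup. Every facet is conjugate to one adjacent to the vertex fixed by $K$. So Lemma \ref{Lemma:Steinberg} applies at every wall, and $U_\lambda$ is invertible on $H$.
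\end{proof}

\section{Arbitrary Residual Representations}\label{Section:All}

We now assume the hypotheses of Theorem \ref{Theorem:All}. Logarithms are to base $p$, and implied constants depend only on $\Pi$ and $\lambda$ unless we say otherwise. Let $N_\kappa(\xi)$ be the number of slopes of $U_\lambda$ on $S_\kappa$ which are at most $\tau\xi$. By Theorem \ref{Theorem:Main}(i), $N_\kappa(\xi)=O(\xi^d)$ for $\xi\geq1$. Moreover $N_\kappa(\xi)$ is determined by a finite set of coefficients of the characteristic series, which depends only on $\xi$. In particular it is locally constant in $\kappa$. We must show that $N_\kappa(\xi)=A_\kappa\xi^d+O(\xi^{d-1})$.

We use subharmonic functions on Berkovich curves \cite{Thuillier}. These include the logarithms of absolute values of analytic functions. They are stable under maxima, uniform limits and finite pushforward. They satisfy the maximum principle, and bounded ones extend across isolated rigid points.

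\subsection{Subharmonic Functions on the Eigenvariety}

Let $Z$ be a connected smooth curve of regular weights on which $\tau$ is not constant. Pull back the eigenvariety \cite{Chenevier,BHS} to $Z$ and normalize. This gives a smooth curve $\cC\to Z$, with a multiplicity on each component, whose fibres list the eigensystems of finite slope. Locally on $Z$, the points of bounded slope lie in a piece which is finite over $Z$. The functions $\tau$ and $g=v(U_\lambda)$ are harmonic on $\cC$.

Since $\bar r$ is absolutely irreducible, $\cC$ carries a representation of $G_{\Q_p}$ by matrices of functions bounded by $1$. Let $D$ be its $(\varphi,\Gamma)$-module over the Robba ring. Remove a suitable discrete set of points from $\cC$. Then $D$ has a triangulation, whose graded pieces have local generators on which $\Q_p^\times$ acts by characters $\delta_1,\dots,\delta_n$ \cite[Cor.~6.3.10, Thm.~6.3.13]{KPX}. Suitably normalized, $(\delta_j)$ is the character of $T(\Q_p)$ given by the weight and the $U_\lambda$, multiplied by fixed powers of the cyclotomic character. (The algebraic characters allowed in \cite[Thm.~6.3.13]{KPX} are trivial wherever the Sen weights are distinct modulo $\Z$, and such points are dense in $\cC$.) So, with $c_j=\delta_j(1+p)$, we have
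$$g=\sum_j\lambda_j\,v(\delta_j(p)),\qquad v(c_i/c_j-1)=\tau\quad(i\neq j).$$

\begin{proposition}\label{Prop:Psi}
There is a constant $c_0>0$ with the following property. If $h$ is harmonic on an open subset of $\cC$ and $|h|\leq c_0\tau$, then there is a continuous subharmonic function $\Psi_h$ on that subset with
$$\Psi_h=gh/\tau+O(\tau).$$
\end{proposition}

\begin{proof}
Work first over a small affinoid of $\cC$. By \cite[\S4.2]{BC}, the integral overconvergent module of our representation becomes free over a finite extension of $\Q_p$. Inducing back to $\Q_p$ embeds $D$ in a module with an integral basis. For a section $s$ and a point $z$, let $|s|_{z,r}$ be the largest Gauss norm of its coordinates on the circle $v(X)=r$. As $r\to0$, the matrices of $\varphi$ and $\Gamma$ and their inverses have norm $p^{O(r)}$, uniformly on the affinoid. At a rigid point $z$, our norm agrees up to a factor $p^{O(r)}$ with the one given by any basis of the integral overconvergent module at $z$. (The constants in $O(r)$ depend on the choices, but they disappear in the limits below.) We do the same for the dual of $D$.

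Let $\gamma\in\Gamma$ correspond to $1+p$. Consider closed annuli inside $\tau/p^{i+1}<v(X)<\tau/p^i$, for large $i$. By Lemma \ref{Lemma:Gamma} in the appendix, the generator of the $j$-th graded piece lifts there to a unique section $s_j$ with $\gamma s_j=c_js_j$. This section is analytic in $z$. By uniqueness, $\varphi(s_j)=\delta_j(p)s_j$. Let $(s_j^\vee)$ be the dual basis. For $\tau/p<r<\tau$, put
\begin{align*}
\psi_j(z,r)&=\lim_{i\to\infty}\big(\log|s_j|_{z,r/p^i}-i\,v(\delta_j(p))\big),\\
\psi_j^\vee(z,r)&=\lim_{i\to\infty}\big(\log|s_j^\vee|_{z,r/p^i}+i\,v(\delta_j(p))\big).
\end{align*}
Successive terms differ by $O(p^{-i})$, so the convergence is locally uniform. The logarithm of a Gauss norm has the form $\max_k(\log|a_k(z)|-kr)$. Hence both functions are convex in $r$, and they become subharmonic in $z$ when a harmonic function is substituted for $r$.

We now estimate them at a rigid point. Over the completed field of the circle $v(X)=r/p^i$, choose an orthogonal basis $(e_j)$ of $D$ which is adapted to the triangulation and lifts the generators. Then
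$$\gamma e_j=c_je_j+\sum_{k<j}b_{kj}e_k,\qquad |b_{kj}e_k|\leq p^{o(1)}|e_j|\quad(i\to\infty).$$
Solve successively for the coefficients in $s_j=e_j+\sum_{k<j}a_{kj}e_k$. Each step inverts some $c_k\gamma-c_j$, so Lemma \ref{Lemma:Gamma} gives $|a_{kj}e_k|\leq p^{O(\tau)+o(1)}|e_j|$. The inverse of this unipotent matrix satisfies a bound of the same form. Therefore
\begin{equation}\label{Eq:Pinch}
\psi_j=\psi_j^0+O(\tau),\qquad\psi_j^\vee=-\psi_j^0+O(\tau),
\end{equation}
where $\psi_j^0$ is defined like $\psi_j$, using $|e_j|=|e_1\wedge\dots\wedge e_j|/|e_1\wedge\dots\wedge e_{j-1}|$.

These wedge products are sections over the whole Robba ring. So $\psi_j^0$ is a continuous function of all $r>0$, and $\psi_j^0(\tau/p)=\psi_j^0(\tau)+v(\delta_j(p))$. By Equation \ref{Eq:Pinch}, on $(\tau/p,\tau)$ it is within $O(\tau)$ of both a convex and a concave function. It is therefore within $O(\tau)$ of its chord. We conclude that
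$$\psi_j(z,r)+\psi_j^\vee(z,r_0)=v(\delta_j(p))\,\frac{r_0-r}{\tau(1-1/p)}+O(\tau).$$
By continuity this holds at all points $z$. The left side is independent of the local generators and of the embedding of $D$, so it is defined globally. Finally, take $c_0=1/(4\max|\lambda_j|)$, put
$$r_0=\tfrac12\tau(1+1/p),\qquad r_j=r_0-\lambda_j(1-1/p)h,$$
and let $\Psi_h=\sum_j\big(\psi_j(z,r_j)+\psi_j^\vee(z,r_0)\big)$.
\end{proof}

\subsection{Comparing Weights}

Fix the restriction of the weight to $\Delta$. The regular weights of radius $\tau_0=1/(p-1)$ then form an affinoid with irreducible reduction. Let $N_0(\xi)$ be the counting function at its Gauss point.

\begin{proposition}\label{Prop:Compare}
There is a constant $R$ such that, for every regular $\kappa$ with the given restriction to $\Delta$ and every real $\xi$,
$$|N_\kappa(\xi)-N_0(\xi)|\leq3\,\partial(\xi),\qquad\text{where }\ \partial(\xi)=N_0(\xi+2R)-N_0(\xi-2R).$$
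\end{proposition}

\begin{proof}
Put $y=g/\tau-\xi$ on $\cC$, so that $\tau y$ is harmonic. On the set $|y|<R$, apply Proposition \ref{Prop:Psi} to $h=-c_0\tau y/R$. We obtain a subharmonic function
$$Q=2\tau+\frac{4\Psi_h}{c_0R}+\frac{4\xi\tau y}{R^2}=\tau\Big(2-\frac{4y^2}{R^2}\Big)+O(\tau/R).$$
Fix $R$ so large that the error is less than $\tau/2$. This choice is independent of $Z$ and $\xi$. Define two functions by the following table.
\begin{center}
\begin{tabular}{c||c|c|c|c}
 & $y\leq-R$ & $-R<y\leq0$ & $0\leq y<R$ & $y\geq R$\\ \hline
$B_+$ & $\tau$ & $\max(\tau,Q)$ & $\max(0,Q)$ & $0$\\
$B_-$ & $-\tau$ & $\max(-\tau,Q-\tau)$ & $\max(0,Q-\tau)$ & $0$
\end{tabular}
\end{center}
Adjacent formulas agree near each junction, so $B_+$ and $B_-$ are subharmonic. Their pushforwards $F_\pm$ to $Z$ are subharmonic as well. At a point of $Z$ with counting function $N$, put $N^\pm=N(\xi\pm R)$. Then
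\begin{equation}\label{Eq:Sandwich}
\begin{aligned}
N^-&\leq F_+/\tau\leq N^-+3(N^+-N^-),\\
-N^+&\leq F_-/\tau\leq-N^++3(N^+-N^-).
\end{aligned}
\end{equation}

We now choose $Z$. By local constancy we may assume that $\kappa$ is defined over a finite extension of $\Q_p$. Let $\kappa'$ be a sufficiently general rigid point of radius $\tau_0$, at which the finitely many relevant coefficients attain their sup norms. Choose $\pi_0$ of valuation $\tau_0$, and $w_1\not\equiv1$ of valuation $\tau_0-\tau(\kappa)$. Consider the curve
$$(T_1,\dots,T_n)=\pi_0\,(\mathbf{a}/w+\mathbf{b})$$
which passes through $\kappa'$ at $w=1$ and through $\kappa$ at $w=w_1$. The vectors $\mathbf{a}$ and $\mathbf{b}$ are integral. The entries of $\mathbf{a}$ have distinct residues; this is automatic if $\tau(\kappa)<\tau_0$, and holds for general $\kappa'$ otherwise. Let $Z$ be the region where $0\leq v(w)<\tau_0$ and the entries of $\mathbf{a}+\mathbf{b}w$ have distinct residues. Its points are regular of radius $\tau=\tau_0-v(w)$.

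The only boundary point of $Z$ is the Gauss point $\zeta$ of $|w|=1$. By the choice of $\kappa'$, the counting function there agrees with $N_0$ up to $\xi+R$. At the open end of $Z$ we have $\tau\to0$, and hence $F_\pm\to0$. So the subharmonic function $F_\pm-\tau F_\pm(\zeta)/\tau_0$ is at most $0$ on $Z$. Apply this at a point near $\kappa$ which does not lie under a removed point of $\cC$. Equation \ref{Eq:Sandwich} then gives
$$N_\kappa^-\leq N_0^-+3(N_0^+-N_0^-),\qquad N_\kappa^+\geq N_0^+-3(N_0^+-N_0^-).$$
Replacing $\xi$ by $\xi+R$ and by $\xi-R$ respectively proves the proposition.
\end{proof}

\subsection{The Final Count}

It remains to determine $N_0$, and here we use classical forms. Let $\mu=(k-1)(n-1,\dots,1,0)$, and let $\chi$ be regular of conductor $p^2$. Such characters exist because $p\geq n$.

\begin{lemma}\label{Lemma:Count}
The slopes of $S^{\cl}_{\mu\chi}$ and the multiset in Theorem \ref{Theorem:Classical} have the same cardinality, and their pairings with $\lambda$ are $O(k)$. Taken over all regular $\chi$ of conductor $p^2$ together, both have mean $k\rho$.
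\end{lemma}

\begin{proof}
We follow Ye \cite[\S\S4--5]{Ye}. Write the locally $V_\mu$-algebraic vectors of $\Pi[1/p]$ as $V_\mu\otimes\pi$, with $\pi$ smooth. The finite slope part of $S^{\cl}_{\mu\chi}$ is the $\chi$-part of the Jacquet module of $\pi$. By the theory of principal series types \cite{Roche}, this has the same dimension as the $\chi$-eigenspace of $J=T(\Z_p)K_1$ in $\pi$. That eigenspace is $\Hom_{\Delta I_1}(V_\mu\otimes\Ind_J^{\Delta I_1}\chi,\Pi[1/p])$. The group $\Delta$ acts on the induced representation by the characters $\chi\omega_a^{-1}$ with $0\leq a_\alpha<p$. Since $M$ is free, the cardinalities agree.

An irreducible constituent of $\pi$ which contributes is a full principal series, because $\chi$ is regular. It gives one form for each of the $n!$ conjugates of $\chi$. Their slopes are $\mu+\rho+w\nu$ for a fixed $\nu$, and they vanish on the centre. So their mean is $k\rho$. Each pairs nonnegatively with $\lambda$, so each pairing is $O(k)$. The explicit multiset, taken over all $\chi$, has mean $(k-1)\rho+\rho$.
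\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:All}]
Let $N_H(\xi)$ count the $s\in\cH_\kappa$ with $\dia{s,\lambda}\leq\xi$. Counting lattice points in a simplex gives $N_H(\xi)=A_\kappa\xi^d+O(\xi^{d-1})$. Put
$$E=N_0-N_H,\qquad L(\xi)=\int_{-\infty}^\xi E.$$
By Theorem \ref{Theorem:Main}(i) we have $L\leq0$. Let $L_{\mathrm{tot}}$ be the sum of the functions $L$ over all characters of $\Delta$. By Proposition \ref{Prop:Compare}, it suffices to prove that $E(\xi)=O(\xi^{d-1})$.

Write $\nabla_b\phi(\xi)=\phi(\xi)-\phi(\xi-b)$. Let $k$ be a positive multiple of $p-1$, so that all the weights $(w\cdot\mu)\chi$ agree on $\Delta$. By the Weyl denominator formula, the alternating sum of shifts in Equation \ref{Eq:BGG} is the operator $\prod_\alpha\nabla_{k(p-1)\dia{\alpha,\lambda}}$. Applied to $N_H$, it counts the multiset of Theorem \ref{Theorem:Classical}. Applied to $N_0$, it counts the classical slopes, up to the errors in Proposition \ref{Prop:Compare}. This operator divides $\nabla_{kb}^d$, where $b=(p-1)\prod_\alpha\dia{\alpha,\lambda}$. So for a suitable constant $C_1$ and all $\xi\geq C_1k$, Lemma \ref{Lemma:Count} gives
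\begin{align}
\nabla_{kb}^dE(\xi)&=O\Big(\sum_{j=0}^{db}\partial(\xi-jk)\Big),\label{Eq:Diff1}\\
\nabla_{kb}^dL_{\mathrm{tot}}(\xi)&=O(\xi^d).\label{Eq:Diff2}
\end{align}
The first estimate uses the equality of cardinalities. The second also uses the equality of means, and the bound $\int^\xi\partial=O(\xi^d)$.

Since $L_{\mathrm{tot}}$ has derivative $O(\xi^d)$, Equation \ref{Eq:Diff2} holds for all real $0<k\leq\xi/C_1$. By Whitney's theorem on bounded $d$-th differences \cite{Whitney}, for a small fixed $\epsilon$ the function $L_{\mathrm{tot}}$ is within $O(\xi^d)$ of a polynomial of degree less than $d$ on $[\xi,(1+\epsilon)\xi]$. Apply this at $\xi_i=(1+\epsilon/2)^i$. Consecutive polynomials differ by $O(\xi_i^d)$ on the overlap of their intervals, and hence by $O(\xi_i\xi^{d-1})$ at any $\xi\geq\xi_i$. Summing over $i$ gives $L_{\mathrm{tot}}(\xi)=O(\xi^d)$. All its summands have the same sign, so $L(\xi)=O(\xi^d)$.

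Now average Equation \ref{Eq:Diff1} over the allowed $k\leq\xi/C_1$. For $j\geq1$, the sum over $k$ of $\partial(\xi-jk)$ is $O(\xi^d)$. So is the sum of $E(\xi-jkb)$, because both the integral and the total variation of $E$ are $O(\xi^d)$. We obtain
$$|E(\xi)|\leq C_2\,\partial(\xi)+O(\xi^{d-1})=C_2\big(E(\xi+2R)-E(\xi-2R)\big)+O(\xi^{d-1}).$$
Since $N_0$ is increasing, $E(\xi)$ lies between $E(\xi-2R)$ and $E(\xi+2R)$, up to $O(\xi^{d-1})$. With $\theta=C_2/(1+C_2)<1$, it follows that
\begin{align*}
E(\xi-2R)&\leq\theta E(\xi+2R)+O(\xi^{d-1}),\\
-E(\xi+2R)&\leq-\theta E(\xi-2R)+O(\xi^{d-1}).
\end{align*}
Iterate the first inequality forwards, using that $E$ has polynomial growth. Iterate the second backwards. Together they give $E(\xi)=O(\xi^{d-1})$.
\end{proof}

\begin{remark}
Take $\mu=0$ in Equation \ref{Eq:BGG}, and let the conductor of a regular $\chi$ with $m_\chi\neq0$ tend to infinity. Theorem \ref{Theorem:All} shows that the classical slopes of $U_\lambda$ become distributed like $\sum_{\alpha>0}x_\alpha\dia{\alpha,\lambda}$, where the $x_\alpha$ are independent and uniform on $[0,1]$.
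\end{remark}

\section{Explicit Checks of the Main Theorem}\label{Section:Verify}

Take first $G=\GL_2$ and $F=\Q_p$, with $\Pi$ totally ordinary and $\dim H=1$. Theorem \ref{Theorem:Main} gives the $U_p$-slopes $\tau(a-\lfloor a/p\rfloor)$, where $a$ runs over one residue class modulo $p-1$. For $p\geq11$, Wang \cite{Wang} proves that the slopes in the tr\`es ramifi\'ee case are those of a ghost series, whose successive coefficients differ in degree by exactly these numbers $a-\lfloor a/p\rfloor$. So the two results agree where both apply.

For a check in higher rank, take $G=\GL_3$ over $\Q_7$, with simple roots $\alpha_1$ and $\alpha_2$. Suppose that $\Pi$ is totally ordinary and that $H$ is a line on which $\Delta$ acts trivially. Let $\mu=0$, and let $\chi$ be regular of conductor $49$ and trivial on $\Delta$. Theorem \ref{Theorem:Classical} asks for the triples $0\leq a_1,a_2,a_3\leq6$ for which $a_1+a_3$ and $a_2+a_3$ are divisible by $6$. There are $13$ of them. They give the slope $\rho=\alpha_1+\alpha_2$ seven times, and once each the slopes
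$$0,\quad\alpha_1,\quad\alpha_2,\quad2\alpha_1+\alpha_2,\quad\alpha_1+2\alpha_2,\quad2\alpha_1+2\alpha_2.$$
These six are the elements $\rho-w\rho$. So the multiset is symmetric about $\rho$ under the Weyl group, as the refinements of a principal series require. This symmetry played no part in the proof of Theorem \ref{Theorem:Classical}.

\appendix

\section{Inverting $\gamma-c$ on an Annulus}\label{Section:Appendix}

The following lemma is a twisted form of an estimate of Cherbonnier and Colmez \cite{CC}. What matters for us is that the bound does not depend on the radius. Put $u=1+X$, so that $\varphi(u)=u^p$ and $\gamma(u)=u^{1+p}$. Let $\mathcal{E}_r$ be the completion of the field of rational functions in $X$, over a finite extension of $\Q_p$, for the Gauss norm with $v(X)=r$.

\begin{lemma}\label{Lemma:Gamma}
Suppose that $v(c-1)=\tau$ with $0<\tau\leq1/(p-1)$, and that $r\notin\tau p^{\Z}$. Then $\gamma-c$ is bijective on $\mathcal{E}_r$, and its inverse has norm at most $p^{(p+1)\tau}$. It is also bijective on the functions on a closed annulus over a reduced affinoid base, provided these hypotheses hold at every point of the base and every radius of the annulus.
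\end{lemma}

\begin{proof}
On $\mathcal{E}_r$, the operator $\gamma-1$ has norm at most
$$|\gamma(X)-X|/|X|=p^{-\min((p-1)r,\,1)}.$$
If $r>\tau$, this is less than $|c-1|$. A geometric series then gives an inverse of norm $p^\tau$.

If $r<\tau$, we have $\mathcal{E}_r=\bigoplus_{i=0}^{p-1}u^i\varphi(\mathcal{E}_{pr})$. The projections have norm at most $p^{(p-1)r}$, because $1,X,\dots,X^{p-1}$ is an orthogonal basis over $\varphi(\mathcal{E}_{pr})$. On the $i$-th summand, $\gamma-c$ becomes the operator
$$u^i\gamma-c=(u^i-c)\gamma+c(\gamma-1)$$
on $\mathcal{E}_{pr}$. For $i\neq0$, the function $u^i-c$ is a unit of norm $p^{-\min(pr,\tau)}$. This exceeds the norm of $\gamma-1$, so the operator has an inverse of norm at most $p^\tau$. For $i=0$ we repeat the argument with $pr$ in place of $r$. The radii below $\tau$ which occur have sum less than $p\tau/(p-1)$. So the projections cost at most $p^{p\tau}$ in total, which gives the bound. The same decompositions and series apply over an annulus and an affinoid base.
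\end{proof}

\end{document}
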